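\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title{Flat surface bundles and Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every surface bundle over a closed surface, with fiber genus at least $2$ and monodromy in the Torelli group, admits a smooth flat connection. The same holds for monodromy in a congruence subgroup of level at least $3$. We also show that a nonelementary irreducible representation of a surface group in such a subgroup sends some simple closed curve to a pseudo-Anosov class. For fibers with marked points there is exactly one exception, the point-pushing representation.
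\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be the closed oriented surface of genus $g$. For $g\ge2$, an oriented $\Sigma_g$-bundle over $\Sigma_h$ is determined by its monodromy $\rho\colon\pi_1(\Sigma_h)\to\Mod(\Sigma_g)$. The bundle is \emph{flat} if its total space has a smooth foliation transverse to the fibers. By the theorem of Earle and Eells \cite{EE}, this happens exactly when $\rho$ lifts to $\Diff(\Sigma_g)$. Whether every surface bundle over a surface is flat is a well-known question \cite{KM,BCS,MT}. In this article we answer it for all bundles with monodromy in the Torelli group (Theorem~\ref{thm:flat}). To do so we determine when such a bundle has a simple closed curve in its base with pseudo-Anosov monodromy (Theorem~\ref{thm:simple}).

\begin{theorem}\label{thm:flat}
Let $g\ge2$, $h\ge0$ and $m\ge3$. Every $\Sigma_g$-bundle over $\Sigma_h$ whose monodromy acts trivially on $H_1(\Sigma_g;\Z/m)$ is flat. In particular, every homomorphism from a closed oriented surface group to the Torelli group lifts to $\Diff(\Sigma_g)$.
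\end{theorem}

The theorem applies to the indecomposable Torelli bundles of Baykur and Margalit \cite{BM} and to Salter's Torelli bundles with many fiberings \cite{Salter}. It also applies to many bundles of nonzero signature, since any bundle satisfies the hypothesis after pullback to a finite cover of the base.

Kotschick and Morita \cite{KM} proved that a surface bundle over a surface becomes flat after fiber sum with a trivial bundle over a surface of sufficiently large genus. Their argument uses the perfectness of $\Diff_0(\Sigma_g)$, and commutator length in this group is unbounded by work of Bowden, Hensel and Webb \cite{BHW}. In Theorem~\ref{thm:flat} the base is not changed. The known obstructions in this dimension concern flat connections with extra structure, such as a parallel section or a symmetry; see Bestvina, Church and Souto \cite{BCS}, Bowden \cite{Bowden} and Baykur \cite{Baykur}. The full mapping class group does not lift, by theorems of Morita \cite{Morita} and Markovi\'c \cite{Markovic}.

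\smallskip
A monodromy group may be reducible, so we must also work with the pieces into which it cuts the fiber. We regard a piece as a closed surface $S$ with a finite set $Z$ of marked points. A subgroup of $\Mod(S,Z)$ is \emph{large} if it contains two independent pseudo-Anosov elements. It has \emph{level $m$} if it is induced by mapping classes of an ambient closed surface that act trivially on homology mod $m$; see Section~\ref{sec:mcg}.

\begin{theorem}\label{thm:simple}
Let $h\ge2$ and $m\ge3$, and let $\rho\colon\pi_1(\Sigma_h)\to\Mod(S,Z)$ have large image of level $m$. Then one of the following holds.
\begin{enumerate}
\item Some nonseparating simple closed curve in $\Sigma_h$ has pseudo-Anosov image.
\item There is a homeomorphism $(\Sigma_h,*)\to(S,Z)$ that identifies $\rho$ with the point-pushing homomorphism $\pi_1(\Sigma_h)\to\Mod(\Sigma_h,*)$.
\end{enumerate}
\end{theorem}

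This is an analogue of the theorem of Gallo, Kapovich and Marden \cite{GKM} on simple loops with loxodromic image in $\mathrm{PSL}_2(\mathbb C)$. The exception is necessary, because pushing a point along a simple loop gives a multitwist. Its lift to the surface with boundary is the unit tangent bundle subgroup from which the Torelli Lefschetz fibrations of \cite{BM} are built.

We prove Theorem~\ref{thm:simple} in Section~\ref{sec:simple}. In Section~\ref{sec:comm} we use a simple pseudo-Anosov loop to lift the monodromy on one piece. In Section~\ref{sec:flat} we remove the exceptional case by adding a marked point, and we glue the pieces. We do not settle the flatness question for arbitrary monodromy: our proof of Theorem~\ref{thm:simple} depends on the homological hypothesis.

\section{Background}

We write $[a,b]=aba^{-1}b^{-1}$ and compose maps from right to left. Monodromy and holonomy are treated as homomorphisms.

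\subsection{Mapping class groups}\label{sec:mcg}
Let $\Mod(F)[m]$ be the group of mapping classes of a closed surface $F$ that act trivially on $H_1(F;\Z/m)$, where $m\ge3$. We use the following results of Ivanov \cite{Ivanov}. An element of $\Mod(F)[m]$ fixes every curve that is periodic under it. It is trivial or pseudo-Anosov on each component of the complement of its canonical reduction system. A subgroup of $\Mod(F)[m]$ also has a canonical reduction system, and it preserves each curve of this system and each complementary piece. The group induced on a piece is trivial, infinite cyclic and generated by a pseudo-Anosov class, or large.

Collapsing each boundary component of a piece $P$ to a point gives a pair $(S,Z)$. We write $\Mod(S,Z)$ for the pure mapping class group. A subgroup of $\Mod(S,Z)$ has \emph{level $m$} if, for some embedding of $P$ as an essential subsurface of a closed surface $F$, all its elements are induced by elements of $\Mod(F)[m]$ that preserve $P$ and each of its boundary components. A large subgroup preserves no multicurve and has finite centralizer.

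Each boundary component $\gamma$ of $P$ gives a central extension of $\Mod(S,Z)$ by $\langle T_\gamma\rangle$. Hence a homomorphism $\rho\colon\pi_1(\Sigma_h)\to\Mod(S,Z)$ has an Euler number $e(\rho,\gamma)$. This is the Euler number of the action on the circle of geodesic rays issuing from the puncture, so $|e(\rho,\gamma)|\le2h-2$ for $h\ge1$ by the Milnor--Wood inequality \cite{Wood}. For $h\ge 2$, every integer in this range is the Euler number of a smooth action on the circle \cite{Goldman}.

\subsection{Dual pairs}\label{sec:dual}
A \emph{dual pair} $(a,b)$ consists of two simple loops in $\Sigma_h$ that meet only at the base point, where they cross. Each $ba^n$ is then represented by a nonseparating simple closed curve. A dual pair extends to a generating set of $\pi_1(\Sigma_h)$ with the single relation
\begin{equation}\label{eq:rel}
[a,b]=[x_1,y_1]\cdots[x_{h-1},y_{h-1}].
\end{equation}
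Let $\Phi$ be the fundamental group of $\Sigma_h$ cut along $a$, based on the side for which $\Phi$ contains $a$ and $bab^{-1}$. It is generated by simple loops $z$ that lie in the cut surface and cross $b$ once. Twisting along such a loop shows that $(a,z^kb)$ is a dual pair for every $k\in\Z$. The group $\pi_1(\Sigma_h)$ is generated by $\Phi$ and $b$, and hence by the loops dual to $a$. We write $\alpha=\rho(a)$ and $\beta=\rho(b)$.

\subsection{Subsurface projections}
Let $d_Y$ denote distance between projections to the curve complex of a subsurface $Y$, which may be an annulus \cite{MM}. Two subsurfaces \emph{overlap} if they are neither disjoint nor nested. There is a constant $M_0$ with the following two properties.
\begin{itemize}
\item If $Y$ and $Y'$ overlap and $r$ projects to both, then $d_Y(r,\partial Y')\le M_0$ or $d_{Y'}(r,\partial Y)\le M_0$. This is Behrstock's inequality \cite{Behrstock}.
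\item For given curves $r,r'$, only finitely many $Y$ have $d_Y(r,r')>M_0$.
\end{itemize}
For a curve $\delta$, we write $\tw_\delta(\kappa,\kappa')$ for the signed relative twisting of two markings about $\delta$. It is additive up to a bounded error, and its absolute value is within a bounded distance of $d_\delta(\kappa,\kappa')$.

\subsection{Laminations}\label{sec:lam}
Fix a complete hyperbolic metric of finite area on $S\setminus Z$. Unless we say otherwise, a \emph{lamination} is a compact geodesic lamination that is minimal and filling. Its complementary regions are ideal polygons, possibly once punctured. Two distinct laminations are transverse.

A pseudo-Anosov class $\alpha$ has an attracting lamination $\lambda^u$ and a repelling lamination $\lambda^s$. A pseudo-Anosov homeomorphism $\varphi$ representing $\alpha$ has a flat metric and foliations $\FF^u$, $\FF^s$, and it stretches the leaves of $\FF^u$. Let $Q$ be the union of $Z$ and the singular set.

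The foliation $\FF^u$ is obtained from $\lambda^u$ by a \emph{zipping map} $S\to S$; see \cite{Levitt,CB}. This map is a uniform limit of homeomorphisms isotopic to the identity rel $Z$. It collapses each complementary region of $\lambda^u$ onto the singular leaf through a point of $Q$, and it is injective over the complement of these leaves. If a sequence converges to a point of a singular leaf from one side, then its preimages converge to a single point, determined by that side.

\subsection{Diffeomorphism groups}\label{sec:diff}
Let $\HH$ be the group of orientation-preserving homeomorphisms of $S$ that fix $Z$ pointwise, with the $C^0$ topology. Let $\DD$ be the dense subgroup of diffeomorphisms that are the identity near $Z$. We use two standard facts.

First, let $K$ be a compact subset of an open set $U\subset S$. A smooth embedding of $U$ that is $C^0$-close to the inclusion agrees on $K$ with a diffeomorphism of $S$ that is $C^0$-close to the identity \cite{EK,Munkres}.

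Second, every element in the identity component of the group of compactly supported diffeomorphisms of an open disk or an open annulus is a product of two commutators in that identity component. This is a theorem of Burago, Ivanov and Polterovich \cite{BIP}. For the disk, the group is connected.

\section{Construction of simple pseudo-Anosov loops}\label{sec:simple}

In this section we prove Theorem~\ref{thm:simple}. The idea is that the curves $ba^n$ have larger pseudo-Anosov components than $a$ unless a cancellation occurs. The homological hypothesis allows only one kind of cancellation, and this kind forces $\rho$ to extend to $\Mod(\Sigma_h,*)$.

\subsection{Growth and cancellation}

\begin{lemma}\label{lem:overlap}
Let $\psi\in\Mod(F)[m]$ with $m\ge3$.
\begin{enumerate}
\item If an oriented curve $c$ is disjoint from $\psi c$, then either $\psi c=c$, or the two curves are nonseparating and homologous.
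\item No connected essential subsurface $Y$ with $\chi(Y)<0$ is disjoint from $\psi Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c$ separates, then the left sides of $c$ and $\psi c$ carry the same homology mod $m$, and so do the right sides. This forces $\psi c=c$. If $c$ does not separate, then $c\cup\psi c$ separates, since otherwise some curve would meet $c$ once and miss $\psi c$. So $[\psi c]=\pm[c]$, and the sign is positive because $m\ge3$. This proves (1).

Suppose $Y\cap\psi Y=\emptyset$. The intersection form mod $m$ vanishes on $Y$, so $Y$ is planar with at least three boundary curves. Orient them with $Y$ on the left. None is fixed by $\psi$, so each is nonseparating and homologous to its image. Let $c$ and $c'$ be two of them. The pair $c\cup\psi c$ separates $Y$ from $\psi Y$. The class $[c']=[\psi c']$ is carried by both sides, so $[c']=\pm[c]$. Hence two boundary curves of $Y$ have the same class. They separate $F$, and the left side of one is the right side of the other. This is impossible, as $Y$ is connected.
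\end{proof}

In the next two lemmas $\alpha$ and $\beta$ lie in a subgroup of $\Mod(S,Z)$ of level $m$.

\begin{lemma}\label{lem:growth}
Suppose that $Y$ is a pseudo-Anosov component of $\alpha$, or that $\alpha$ is a multitwist and $Y$ is an annulus about one of its twist curves. If $\beta Y$ overlaps $Y$, then for large $n$ the element $\beta\alpha^n$ has a pseudo-Anosov component that properly contains $Y$.
\end{lemma}

\begin{proof}
Put $\phi=\beta\alpha^n$ and $Y_j=\phi^jY$. Both $Y_1=\beta Y$ and $Y_{-1}=\alpha^{-n}\beta^{-1}Y$ overlap $Y$, and $d_Y(\partial Y_{-1},\partial Y_1)\to\infty$ with $n$. Take $n$ large. Behrstock's inequality and induction show that $Y_i$ overlaps $Y_j$ for $i\ne j$. They also give a uniform bound for $d_{Y_j}(\partial Y_i,\partial Y_{j-1})$ when $i<j$, and for $d_{Y_j}(\partial Y_i,\partial Y_{j+1})$ when $i>j$.

Suppose a curve $r$ fixed by $\phi$ projects to $Y$. The numbers $d_{Y_j}(r,\partial Y_{j-1})$ and $d_{Y_j}(r,\partial Y_{j+1})$ do not depend on $j$, and one of them is large. Then $d_{Y_j}(r,\partial Y_0)>M_0$ for all $j>0$ or for all $j<0$, which is impossible. So $Y$ lies in a component of the complement of the canonical reduction system of $\phi$. Since $\phi Y\ne Y$, this component is pseudo-Anosov and properly contains $Y$.
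\end{proof}

\begin{lemma}\label{lem:cancel}
Suppose that $\alpha=\prod_\delta T_\delta^{t(\delta)}$ and all the elements $\beta\alpha^n$ are multitwists. Let $\gamma$ be a twist curve of $\alpha$ with $\beta\gamma\ne\gamma$. Then exactly one of $\beta\gamma$ and $\beta^{-1}\gamma$ is a twist curve of $\alpha$, and its exponent is $-t(\gamma)$.
\end{lemma}

\begin{proof}
Put $\phi=\beta\alpha^n$. By Lemma~\ref{lem:growth}, the curve $\phi\gamma=\beta\gamma$ is disjoint from $\gamma$. We claim that $\phi^j\gamma$ crosses $\gamma$ when $|j|\ge2$. Write $\phi=\prod T_{r_i}^{n_i}$. For $|j|\ge3$ the claim follows from the inequality
\[
i(\phi^j\gamma,\gamma)\ge\sum_i(|jn_i|-2)\,i(\gamma,r_i)^2
\]
of \cite[Lemma 4.2]{Ivanov}. If $\phi^2\gamma$ missed $\gamma$, then $\gamma$, $\phi\gamma$, $\phi^2\gamma$ would be distinct, disjoint, homologous curves in the ambient surface. The region between the first two would then be disjoint from its image, contrary to Lemma~\ref{lem:overlap}.

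Fix a marking $\kappa$, and put $t(\delta)=0$ when $\delta$ is not a twist curve. Then $\tw_\delta(\kappa,\phi\kappa)=n\,t(\beta^{-1}\delta)+O(1)$, uniformly in $\delta$ and $n$. By the claim, for fixed $k\ge2$ we obtain
\[
\tw_\gamma(\phi^{-k}\kappa,\phi^k\kappa)=n\bigl(t(\beta^{-1}\gamma)+t(\gamma)+t(\beta\gamma)\bigr)+O(k).
\]

Let $r$ be a twist curve of $\phi$ that crosses $\gamma$. We can choose $k$, independently of $n$, so that $d_r(\gamma,\phi^{\pm k}\gamma)>M_0$. Then $d_\gamma(r,\phi^{\pm k}\gamma)\le M_0$. The curve $\phi^{\pm k}\gamma$ has bounded intersection with the marking $\phi^{\pm k}\kappa$. So the left side of the last display is bounded independently of $n$, and
\[
t(\beta^{-1}\gamma)+t(\gamma)+t(\beta\gamma)=0 .
\]
Finally, $\beta\gamma$ and $\beta^{-1}\gamma$ are not both twist curves of $\alpha$, because $\phi\gamma$ crosses $\phi^{-1}\gamma$.
\end{proof}

\subsection{The exceptional representation}
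We need de Pool's description of multitwists that satisfy the braid relation \cite{dP}. If $\tau\tau'\tau=\tau'\tau\tau'$ and the multitwists $\tau$, $\tau'$ have no common curve, then
\[
\tau=\prod_{i=1}^kT_{u_i}^{\epsilon_i},\qquad \tau'=\prod_{i=1}^kT_{v_i}^{\epsilon_i},
\]
where $\epsilon_i=\pm1$, $i(u_i,v_i)=1$, and $i(u_i,v_j)=0$ for $i\ne j$.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $G$ be the image of $\rho$. Suppose first that the image of some nonseparating simple closed curve has a pseudo-Anosov component. Choose such a curve $a$ and such a component $Y$ of the largest possible complexity. If $b$ is dual to $a$ and $\beta Y\ne Y$, then $\beta Y$ overlaps $Y$ by Lemma~\ref{lem:overlap}. Lemma~\ref{lem:growth} then contradicts maximality. So every dual loop preserves $Y$, and therefore $G$ does. Hence $Y=S\setminus Z$, and (1) holds.

From now on, every nonseparating simple closed curve maps to a multitwist. We prove (2) in three steps.

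\smallskip
\emph{Step 1: Dehn twists of the base act by conjugation.} Fix a dual pair $(a,b)$, and let $\sigma$ be the set of twist curves of $\alpha$. Let $D$ be the set of $\gamma\in\sigma$ with $\beta^{-1}\gamma\in\sigma$ and $\beta\gamma\ne\gamma$. By Lemma~\ref{lem:cancel}, $\beta\gamma\notin\sigma$ for $\gamma\in D$.

We claim that $\rho(\Phi)$ fixes each $\gamma\in D$. Let $z$ be one of the generators of $\Phi$ from Section~\ref{sec:dual}, and put $\zeta=\rho(z)$. Apply Lemma~\ref{lem:cancel} to the dual pairs $(a,z^kb)$. For each $k$, either $\zeta^k\beta\gamma\in\sigma$ or $\beta^{-1}\zeta^{-k}\gamma\in\sigma$. If the first alternative held for infinitely many $k$, then $\beta\gamma$ would be periodic under $\zeta$, hence fixed, hence in $\sigma$. So the second alternative holds for infinitely many $k$, and $\zeta\gamma=\gamma$.

Next, $\beta$ fixes no $\gamma\in\sigma$. Otherwise some $\zeta\beta$ would move $\gamma$, since $G$ fixes no curve. Applying Lemma~\ref{lem:cancel} and the claim to $(a,zb)$, we would find that $\rho(\Phi)$ fixes $\gamma$ or $\zeta\beta\gamma=\zeta\gamma$. In both cases $G$ would fix $\gamma$.

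Thus $\sigma=D\sqcup\beta^{-1}D$. Put $\tau=\prod_{\gamma\in D}T_\gamma^{t(\gamma)}$. By Lemma~\ref{lem:cancel} we have $\alpha=\beta^{-1}\tau^{-1}\beta\tau$, that is, $\tau^{-1}\beta\tau=\beta\alpha$. Also $\tau$ commutes with $\rho(\Phi)$. The automorphism that fixes $\Phi$ and sends $b$ to $ba$ is a Dehn twist or its inverse. We conclude that for each nonseparating curve $c$ in $\Sigma_h\setminus\{*\}$ there is a multitwist $\tau_c$ with
\[
\rho\circ T_c=\tau_c\,\rho\,\tau_c^{-1}.
\]
Moreover, the curves of $\tau_c$ are fixed by the image of $\pi_1(\Sigma_h\setminus c,*)$.

\smallskip
\emph{Step 2: each $\tau_c$ is a single twist.} Let $C$ be the centralizer of $G$, which is finite. If two multitwists normalize $G$ and induce the same automorphism of it, then they differ by an element of $C$. Some powers of them with the same exponent then agree, so they are equal. Hence $\tau_c$ is unique. It follows that $C$ commutes with each $\tau_c$, and that $\tau_{T_cc'}=\tau_c\tau_{c'}\tau_c^{-1}$. In particular, all the $\tau_c$ are conjugate, and they are nontrivial since $G$ is.

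If $c$ and $c'$ are disjoint, then $\tau_c$ and $\tau_{c'}$ commute. If they meet once, then $\tau_c$ and $\tau_{c'}$ satisfy the braid relation. In the latter case they have no common curve, since such a curve would be fixed by $G$.

Take the Humphries generators of $\Mod(\Sigma_h,*)$; see \cite{FM}. They are the twists about a chain $c_1,\dots,c_{2h}$ and about one boundary curve $c_0$ of a neighborhood of $c_1\cup c_2\cup c_3$. Their intersection graph is a tree in which distinct vertices have distinct sets of neighbors. By de Pool's theorem, the curves of the $\tau_{c_i}$ therefore form $k$ disjoint copies of this configuration, with a constant exponent $\pm1$ on each copy.

Inner automorphisms of $\pi_1(\Sigma_h)$ are products of the $T_{c_i}^{\pm1}$. So $G$ lies in the group generated by $C$ and the $\tau_{c_i}$. This group preserves the boundary of a neighborhood of the $k$ copies, which must therefore be inessential. Hence $k=1$. Write $\tau_{c_i}=T_{d_i}^\epsilon$ with $\epsilon=\pm1$.

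\smallskip
\emph{Step 3: identification of $\rho$.} We have $(T_{c_1}\cdots T_{c_{2h}})^{4h+2}=1$ in $\Mod(\Sigma_h,*)$. By the chain relation, the twist about the boundary of a neighborhood of $d_1\cup\dots\cup d_{2h}$ lies in $C$. This boundary is thus inessential, so $S$ has genus $h$ and $|Z|\le1$.

Choose a homeomorphism $\iota\colon\Sigma_h\to S$ with $\iota c_i=d_i$ for $i\ge1$, taking $*$ to $Z$ if $Z\ne\emptyset$, and preserving orientation exactly when $\epsilon=1$. The chain relation for $c_1,c_2,c_3$ and the uniqueness in Step 2 show that $d_0$ is a boundary curve of a neighborhood of $d_1\cup d_2\cup d_3$. After composing $\iota$ with the hyperelliptic involution that preserves the chain, if necessary, we have $\iota c_0=d_0$.

Thus $\tau_{c_i}=\iota T_{c_i}\iota^{-1}$ for all $i$. So $\rho$ agrees modulo $C$ with the point-pushing homomorphism transported by $\iota$. If $Z=\emptyset$, this would make $G$ finite. Hence $|Z|=1$. The $\tau_{c_i}$ now generate $\Mod(S,Z)$, whose center is trivial, so $C=1$. This proves (2).
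\end{proof}

\section{Construction of commutators}\label{sec:comm}

In this section we lift the monodromy on one piece, up to an error near the marked points. No homological hypothesis is needed.

\begin{proposition}\label{prop:piece}
Let $\rho\colon\pi_1(\Sigma_h)\to\Mod(S,Z)$ have large image, and suppose that some nonseparating simple closed curve has pseudo-Anosov image. Then there are generators as in \eqref{eq:rel}, representatives $a,b,x_i,y_i\in\DD$ of their images, and a union $N$ of disjoint closed disks about the points of $Z$, such that
\begin{enumerate}
\item each $x_i$ and $y_i$ is the identity on $N$, and
\item relation \eqref{eq:rel} holds outside a compact subset of the interior of $N$.
\end{enumerate}
\end{proposition}

We first choose the $x_i$ and $y_i$ so that the right side of \eqref{eq:rel} carries one lamination to another. We then show that any such homeomorphism is a limit of commutators in the required mapping classes. Finally we remove the small error.

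\subsection{Pairs of laminations}
Call a lamination $\mu\ne\lambda^s$ \emph{clean} if every arc of $\mu$ in a complementary region of $\lambda^s$ cuts off an unpunctured disk containing exactly one spike.

\begin{lemma}\label{lem:clean}
There is a dual pair $(a,b)$ such that $\alpha$ is pseudo-Anosov and $\beta\lambda^u$ is clean and different from $\lambda^u$.
\end{lemma}

\begin{proof}
Among nonseparating simple closed curves with pseudo-Anosov image, choose $a$ so that the foliations of $\alpha$ have as many singularities outside $Z$ as possible. The stabilizer of $\{\lambda^u,\lambda^s\}$ is virtually cyclic, so it misses the image $\beta$ of some dual loop. Then $\beta\lambda^u\notin\{\lambda^u,\lambda^s\}$.

For large $n$, the class $\beta\alpha^n$ is pseudo-Anosov, and its measured laminations converge projectively to $\beta\lambda^u$ and $\lambda^s$. By the theorem of Gardiner and Masur \cite{GM}, the corresponding quadratic differentials, suitably normalized, converge to the one determined by $\beta\lambda^u$ and $\lambda^s$. The zeros of this limit outside $Z$ correspond to the unpunctured regions of $S\setminus(\beta\lambda^u\cup\lambda^s)$ with at least six sides. Each unpunctured complementary region of $\lambda^s$ contains one of these, and an arc violating cleanness produces an additional one. A small perturbation cannot decrease the number of distinct zeros outside $Z$. So $\beta\lambda^u$ is clean, by the choice of $a$.
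\end{proof}

Fix this dual pair, and put $\mu_0=\beta\lambda^u$ and $\mu_1=\alpha\mu_0=[\alpha,\beta]\mu_0$. These laminations are clean and distinct. Note also that $[\alpha,\beta]\lambda^u\ne\lambda^u$, since $\beta^{-1}\lambda^u\notin\{\lambda^u,\lambda^s\}$.

We use the following form of \cite[Lemma 6.1]{CB}.

\begin{lemma}\label{lem:straight}
Given laminations $\mu,\nu$ and $\psi\in\Mod(S,Z)$, some representative of $\psi$ that is the identity near $Z$ carries $(\mu,\nu)$ to $(\psi\mu,\psi\nu)$. If $\mu\ne\nu$, this remains true after one lamination in either pair is moved by a diffeomorphism $C^1$-close to the identity.
\end{lemma}

\begin{proof}
We may assume $\mu\ne\nu$. In the universal cover, a leaf of $\mu$ meets a leaf of $\nu$ once if their endpoints are linked, and otherwise not at all. This persists under a small isotopy, since the leaves stay transverse. So $\psi$ induces a homeomorphism between the two Cantor sets of crossing points, preserving the order along leaves.

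Finitely many leaf segments cut $S$ into the nonrectangular regions of $S\setminus(\mu\cup\nu)$ and small rectangles in which $\mu$ is horizontal and $\nu$ is vertical. The corresponding segments cut the target in the same pattern. Extend the map over the segments, then over each rectangle by interpolating between opposite sides, and then over the remaining disks.
\end{proof}

\begin{lemma}\label{lem:w}
The generators $x_i,y_i$ in \eqref{eq:rel}, and representatives of their images in $\HH$ that are the identity near $Z$, can be chosen so that $w=\prod[x_i,y_i]$ satisfies
\[
w\mu_0=\mu_1\qquad\text{and}\qquad \mu_0\cap w\mu_0\cap w^2\mu_0=\emptyset .
\]
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be the images of the last pair of generators. Put
\[
\nu_0=\mu_0,\quad \nu_1=\eta^{-1}\nu_0,\quad \nu_2=\xi^{-1}\nu_1,\quad \nu_3=\eta\nu_2,\quad \nu_4=\xi\nu_3 .
\]
By Lemma~\ref{lem:straight}, we can choose a representative $y$ of $\eta$ carrying $(\nu_1,\nu_2)$ to $(\nu_0,\nu_3)$, and a representative $x$ of $\xi$ carrying $(\nu_2,\nu_3)$ to $(\nu_1,\nu_4)$. Then $[x,y]\nu_0=\nu_4$. Treating the other handles in the same way, from right to left, gives $w\mu_0=\mu_1$.

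For the second property, we first arrange that $\nu_3\ne\nu_0$, and hence $\nu_2\ne\nu_1$. Some handle moves $\mu_0$. We bring it to the last position, conjugating the handles that it passes. If $\eta\xi\eta^{-1}$ then fixes $\mu_0$, we replace $\xi$ by $\xi\eta$. Neither change affects the product of commutators.

Let $X=\mu_0\cap\mu_1$. By Birman and Series \cite{BS}, a lamination is covered by $p(|\log\varepsilon|)$ strips of width $\varepsilon$, where $p$ is a polynomial. So $X$ has box dimension $0$ and $\nu_3$ has box dimension $1$. In a finite-dimensional family of diffeomorphisms $\theta$ that moves each point of $X$ submersively, almost every $\theta$ therefore satisfies $\theta\nu_3\cap X=\emptyset$. Choose such a $\theta$ that is $C^1$-close to the identity. Repeat the construction of $x$ and $y$ with $\theta\nu_2,\theta\nu_3$ in place of $\nu_2,\nu_3$.

Now let $s$ be a homeomorphism that preserves $\mu_0$ and is supported near $X$, away from $\theta\nu_3$. Replacing $y$ by $s^{-1}y$ changes $w|_{\mu_0}$ to $ws|_{\mu_0}$. The compact set $w^{-1}X$ is nowhere dense in each leaf of $\mu_0$. So a small product box for $(\mu_0,\mu_1)$, with $\mu_0$ horizontal, can be cut along gaps of $\mu_0$ into thin boxes, each containing a vertical strip that misses $w^{-1}X$. We can squeeze the points of $X$ horizontally into these strips, by an arbitrarily small homeomorphism. Doing this successively for finitely many boxes covering $X$, we obtain $s$ with $sX\cap w^{-1}X=\emptyset$. For the new $w$ we have $\mu_0\cap w\mu_0\cap w^2\mu_0=X\cap wX=\emptyset$.
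\end{proof}

Fix these choices. Let $w_0=1,w_1,\dots$ be the right-hand subwords of $w$, and put $\Omega=\bigcup_jw_j\mu_0$. This is a compact, nowhere dense set that contains $\mu_0\cup\mu_1$ and misses $Z$.

\subsection{Approximation by commutators}

\begin{lemma}\label{lem:f}
There are a pseudo-Anosov homeomorphism $\varphi$ representing $\alpha$ and an element $k\in\HH$ with the following properties.
\begin{enumerate}
\item The set $Q$ is disjoint from $\Omega$.
\item The map $k$ is the identity near $Q$, and it moves each point a bounded distance along its leaf of $\FF^s$.
\item The map $f=k\varphi$ carries $\mu_0$ to $\mu_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be an unpunctured complementary region of $\lambda^s$. By cleanness, $\Delta\setminus\mu_i$ has a convex central component $H_i$ that meets every side of $\Delta$ in an interval. A geodesic separating $H_0$ from $H_1$ would meet all the sides, which is impossible. So we can choose $q\in(H_0\cap H_1)\setminus\Omega$. If $\Delta$ is punctured, let $q$ be the puncture.

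The geodesic rays from $q$ to the ideal vertices cut $\Delta$ into triangles. Foliate each triangle by broken geodesics that join its two ideal vertices and have their corner on the perpendicular from $q$ to the opposite side. An arc of $\mu_i$ in the triangle starts on that side, so by convexity it crosses each broken geodesic once. Together with $\lambda^s$, this gives a singular foliation $\FF'$ transverse to $\mu_0$ and $\mu_1$.

Let $J$ be a short arc transverse to $\lambda^s$ and disjoint from $\mu_0\cup\mu_1$, with endpoints on nonboundary leaves of $\lambda^s$. Every half-leaf of $\FF'$ that does not end at a point $q$ meets $J$. Extend the prongs, and the leaves through the endpoints of $J$, until they hit $J$. These arcs cut $S$ into foliated rectangles. The corresponding arcs for the stable foliation, which is obtained by zipping $\lambda^s$, cut $S$ in the same pattern. So a homeomorphism isotopic to the identity carries $\FF'$ to the stable foliation outside a thin neighborhood of $J$. After conjugating the pseudo-Anosov homeomorphism, we may therefore assume that $\FF^s$ is transverse to $\mu_0$ and $\mu_1$, and that (1) holds.

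Now $\varphi\mu_0$ and $\mu_1$ are isotopic, and both are transverse to $\FF^s$. In the universal cover, each of their leaves projects homeomorphically to a line in the tree dual to $\FF^s$. Corresponding leaves project to lines at bounded distance, hence to the same line. So sliding along $\FF^s$ defines a homeomorphism $\varphi\mu_0\to\mu_1$ that has bounded displacement and preserves the order on stable leaves.

Extend it affinely over the stable arcs complementary to $\varphi\mu_0$, except near $Q$. The arcs passing near a point of $Q$ form finitely many one-parameter families. On these, use piecewise affine extensions that fix the part near $Q$, and interpolate along each family to the affine ones. This defines $k$.
\end{proof}

\begin{lemma}\label{lem:approx}
There are $f_n,c_n\in\HH$, representing $\alpha$ and $\beta\alpha^n$, such that $f_n\to f$ and $[f_n,c_n]\to w$. Moreover, for each compact $K\subset S\setminus\mu_0$, the sets $c_n^{-1}K$ eventually lie in any given neighborhood of $Q$.
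\end{lemma}

\begin{proof}
The map $\bar f=w^{-1}f$ preserves $\mu_0$ and represents $\beta\alpha\beta^{-1}$. Let $\pi$ be the composition of a representative of $\beta^{-1}$ carrying $\mu_0$ to $\lambda^u$ with the zipping map.

The maps $\pi\bar f$ and $\varphi\pi$ have lifts that are equivariant for the same automorphism of the fundamental group. They send each leaf or complementary region of $\mu_0$ into the same, possibly singular, leaf of $\FF^u$. By compactness, $\pi\bar f(p)$ and $\varphi\pi(p)$ are joined by an unstable path of bounded length. Hence
\begin{equation}\label{eq:u}
\sup_p d\bigl(\varphi^{-n}\pi\bar f(p),\ \varphi^{-n+1}\pi(p)\bigr)\to0 .
\end{equation}

Put $s_n=\varphi^nk\varphi^{-n}$. This map moves points along stable arcs whose lengths tend to $0$. It is the identity near longer and longer initial segments of the unstable prongs. So for large $n$, a point in its support and the image of that point lie on the same side of any given compact part of a singular unstable leaf. The last property of the zipping map in Section~\ref{sec:lam} now gives
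\begin{equation}\label{eq:s}
\sup\{\,d(p,p') : \pi(p)\in\operatorname{supp}s_n,\ \pi(p')=s_n\pi(p)\,\}\to0 .
\end{equation}

For each $n$, choose a homeomorphism $\pi_n$ representing $\beta^{-1}$ so close to $\pi$ that \eqref{eq:u} and \eqref{eq:s} hold with $\pi_n$ in place of $\pi$, and that $\varphi^{-n}\pi_n$ is within $1/n$ of $\varphi^{-n}\pi$. Put
\[
c_n=\pi_n^{-1}\varphi^n,\qquad f_n=k\,c_n^{-1}\bar fc_n .
\]
By \eqref{eq:u} we have $c_n^{-1}\bar fc_n\to\varphi$, so $f_n\to f$. By \eqref{eq:s} we have
\[
c_nf_nc_n^{-1}=(\pi_n^{-1}s_n\pi_n)\,\bar f\to\bar f .
\]
Thus $[f_n,c_n]\to f\bar f^{-1}=w$. Finally, $\pi(K)$ lies in a bounded part of the singular unstable leaves, and $\varphi^{-n}$ contracts this part to $Q$.
\end{proof}

\subsection{Removing the error}
By Lemma~\ref{lem:w}, there is a compact neighborhood $M$ of $\mu_0$ in $S\setminus Z$ with $M\cap wM\cap w^2M=\emptyset$.

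\begin{lemma}\label{lem:conj}
If $u_n,v_n\in\DD$ both converge to $w$, then there are $\theta_n\in\DD$, converging to the identity, such that $\theta_n^{-1}v_n\theta_n=u_n$ on $M$ for large $n$.
\end{lemma}

\begin{proof}
Omit the index $n$. The set $M\cap w^{-1}M$ has a compact neighborhood $M'$ disjoint from $wM'$. By Section~\ref{sec:diff}, some small element of $\DD$ equals $v^{-1}u$ on $M'$ and is the identity on a fixed neighborhood of $wM'$. After conjugating $v$ by it, we have $v=u$ on $M'$.

Then $vu^{-1}$ is the identity on a fixed neighborhood of $M\cap wM$. So some small $\theta\in\DD$ is the identity on $M$ and equals $vu^{-1}$ on a fixed neighborhood of $wM$. On $M$ we have $\theta^{-1}v\theta=u$.
\end{proof}

Since $[\alpha,\beta]$ moves $\lambda^u$, so does the mapping class of one of the maps $x_i,y_i$. Call this map $z$.

\begin{lemma}\label{lem:mix}
If $V,V'\subset S$ are nonempty and open, then $zf^jV$ meets $f^jV'$ for all large $j$.
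\end{lemma}

\begin{proof}
Work in the completion of the universal cover of $S\setminus Z$ in the flat metric. This space is Gromov hyperbolic, and a lift $\tilde z$ of $z$ is a quasi-isometry of it. There are regular unstable leaves $\ell,\ell'$ such that $\tilde z\ell$ and $\ell'$ have linked endpoints.

Choose regular unstable arcs $I\subset V$ and $I'\subset V'$. Since $k$ has bounded displacement along stable leaves, and $\varphi$ contracts these leaves, suitable lifts of $f^j$ and $\varphi^j$ are at a distance bounded independently of $j$. The foliation $\FF^u$ is minimal. So lifts of $f^jI$ and $f^jI'$ contain arcs that follow longer and longer segments of $\ell$ and $\ell'$ at bounded distance. The quasigeodesics $\tilde z\ell$ and $\ell'$ diverge and have linked endpoints. Therefore the image of the first arc under $\tilde z$ crosses the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piece}]
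We create, in the horizontal leaf through each point of $Q\setminus Z$, a subsurface of genus two with trivial holonomy. These subsurfaces absorb the error.

\smallskip
\emph{Step 1: graphs.} Call a pair of points $(u,v)$ \emph{allowed} if $u$ and $z^{-1}v$ lie in the same component of $S\setminus(\Omega\cup Z)$. This is an open condition. Points with infinite $f$-orbit are generic, because $f$ permutes the stable leaves as $\varphi$ does.

For each $q\in Q\setminus Z$, choose $p$ such that $(q,p)$ is allowed and the points $p_i=f^ip$, for $1\le i\le8$, lie outside $\Omega\cup Z$. Now let $(i,i')$ be one of $(1,3)$, $(2,4)$, $(5,7)$, $(6,8)$. By Lemma~\ref{lem:mix}, there are $j\ge1$ and a nonempty open set of pairs $(v,v')$ for which
\[
(p_i,v),\qquad (p_{i'},v'),\qquad (f^jv,f^jv')
\]
are all allowed. Choose all the points $p,v,v'$, for all $q$ and all $(i,i')$, in distinct infinite $f$-orbits.

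Form a graph $\Gamma_q$ as follows. Its \emph{$a$-edges} join consecutive points of the orbit segments $p,\dots,f^8p$, $\ v,\dots,f^jv$ and $v',\dots,f^jv'$. Its \emph{$z$-edges} are the thirteen allowed pairs just listed, including $(q,p)$. Each vertex has at most one incoming and one outgoing $z$-edge.

Choose small disjoint closed disks $D_u$ about the vertices $u$ of these graphs, with $D_{fu}=fD_u$ along $a$-edges. Choose an open set $O$, with compact closure in $S\setminus(\Omega\cup Z)$, such that for each $z$-edge $(u,v)$ the disks $D_u$ and $z^{-1}D_v$ lie in one component of $O$. Choose $N$ disjoint from $\overline O$ and these disks, and so small that all $x_i,y_i$ are the identity near $N$.

\smallskip
\emph{Step 2: smooth approximation.} Take $n$ large. Approximate $f_n$ and $c_n$ very closely by $a,b\in\DD$. Approximate the $x_i,y_i$ by elements of $\DD$ that are the identity on $N$, and let $W$ be the product of their commutators. By Lemmas~\ref{lem:approx} and~\ref{lem:conj}, after a small conjugation of $a$ and $b$ we have $[a,b]=W$ on $M$.

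Along each orbit segment, replace the disks by the successive images of the first one under $a$. They are still disjoint. Now precompose the smooth map $z$ with a diffeomorphism isotopic to the identity and supported in $O$, so that $zD_u=D_v$ for each $z$-edge $(u,v)$. By the disk theorem, we can prescribe these maps of disks. We do so in such a way that the composite around every cycle of every $\Gamma_q$ is the identity.

This changes $W$ only near $\bigcup_jw_j^{-1}\overline O$, which is disjoint from $\mu_0$. So $W^{-1}[a,b]$ is now supported in a compact set $K\subset S\setminus\mu_0$ that does not depend on $n$. By Lemma~\ref{lem:approx}, for large $n$ the set $b^{-1}K$ lies in the interior of $N\cup\bigcup_qD_q$. Hence
\begin{equation}\label{eq:err}
W^{-1}a=b\,(e_2e_1a)\,b^{-1},
\end{equation}
where $e_1,e_2\in\DD$ are supported in the interiors of $\bigcup_qD_q$ and $N$, respectively.

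\smallskip
\emph{Step 3: absorption.} Let $Y$ be $\Sigma_h$ cut along the loop $a$, with base point on the first boundary component. The maps $a,x_i,y_i$ define a flat $S$-bundle over $Y$, with boundary holonomies $a$ and $W^{-1}a$. The graph $\Gamma_q$ embeds in the leaf through $q$. Let $R_q$ be a regular neighborhood of it in this leaf.

The segment from $p$ to $p_8$ lies on the boundary of the leaf, so all the $z$-edges leave it on the same side. The cycles attached at $(p_1,p_3)$ and $(p_2,p_4)$ therefore cross once, and so do those attached at $(p_5,p_7)$ and $(p_6,p_8)$. Thus $R_q$ has genus two and one boundary component. By Step 2, the disks sweep out disjoint foliated products $R_q\times D_q$.

Let $I\subset\partial R_q$ be a short arc in the boundary of the leaf, just preceding $q$. By Section~\ref{sec:diff}, $e_1|_{D_q}$ is a product of two commutators supported in $D_q$. The corresponding flat $D_q$-bundle over $R_q$ is smoothly trivial, because the structure group is connected. So we can replace the foliation of $R_q\times D_q$ by one with holonomy $e_1|_{D_q}$ along $I$, without changing it near $R_q\times\partial D_q$ or $(\partial R_q\setminus I)\times D_q$.

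Do this for each $q$. The holonomy of the first boundary component becomes $e_1a$. The new holonomies $x_i',y_i'$ represent the same mapping classes as before, and they are still the identity on $N$. The foliation is unchanged near the second boundary component, so the holonomy there changes by conjugation with some $v\in\DD$ isotopic to the identity. Put $W'=\prod[x_i',y_i']$, $a'=e_2e_1a$ and $b'=vb$. Then \eqref{eq:err} gives $W'^{-1}e_1a=b'a'b'^{-1}$, that is,
\[
[a',b']=e_2W' .
\]
Finally, replace $b'$ by $b'a'^{-n}$. This represents $\beta$ and gives the same commutator.
\end{proof}

\section{Construction of flat bundles}\label{sec:flat}

We now remove the error near the marked points. The displacement argument below is adapted from \cite{BIP}.

\begin{lemma}\label{lem:collar}
Let $h\ge2$, and let $P$ be a compact surface with associated pair $(S,Z)$. Suppose that $\rho\colon\pi_1(\Sigma_h)\to\Mod(S,Z)$ satisfies the conclusion of Proposition~\ref{prop:piece}. For each boundary component $\gamma$, let $\chi_\gamma$ be a smooth action of $\pi_1(\Sigma_h)$ on $\gamma$ with Euler number $e(\rho,\gamma)$.

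Then $\rho$ is induced by a smooth action on $P$ that, near each $\gamma$, is the product of $\chi_\gamma$ with the trivial action on an interval. Moreover, the mapping classes in this action can be changed by any homomorphism $\pi_1(\Sigma_h)\to\langle T_\gamma\rangle$, without changing the action near $\partial P$.
\end{lemma}

\begin{proof}
Regard the given maps as compactly supported in the interior of $P$. We treat one boundary component at a time. Put $x=x_1$ and $y=y_1$, and write the desired relation as $[x,y]=W$, where $W$ is a word in the other generators.

Choose a collar $\gamma\times[0,6]$, with $\partial P$ at level $6$, on which $x$ and $y$ are the identity. We arrange that all the generators are the identity on $\gamma\times[2,6]$, and that the error $r=W^{-1}[x,y]$ is supported in $J=\gamma\times[1,2]$ within this collar. On $\gamma\times[4,6]$, modify the generators by level-preserving diffeomorphisms so that they agree with $\chi_\gamma$ on $\gamma\times[5,6]$. This adds a level-preserving error. The hypothesis on the Euler number says that the two errors represent opposite powers of $T_\gamma$.

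Let $\theta$ be a diffeomorphism of the levels that is the identity outside two disjoint open intervals, with the following properties. The first interval contains $[1,2]$, and the second contains $[4,5]$. They are separated by a small closed interval $I_0$ about $3$, and they stay away from $0$ and $6$. On both, $\theta$ moves every point toward $I_0$, and $\theta[1,2]$ is disjoint from $[1,2]$. Let $U_1,U_2$ be the corresponding open annuli, and replace $x$ by $\theta x$. The error is unchanged on $U_1$. On $U_2$ it remains compactly supported and level-preserving, and it represents the same twist as before.

Put $X=yxy^{-1}$ and $X'=W^{-1}x=rX$. Both maps move every point of $U_i$ from the outer end to the end at $I_0$. The map
\[
u=\lim_{j\to\infty}X'^{\,j}X^{-j}
\]
conjugates $X$ to $X'$ on $U_i$, and it is the identity near the outer end. Near the other end it commutes with $X$, so it induces a diffeomorphism of the orbit torus.

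On the first torus, this diffeomorphism is supported in a horizontal annulus. On the second it preserves levels, so it is a product of two diffeomorphisms supported in horizontal annuli. By Section~\ref{sec:diff}, on each torus it is a product of a twist and commutators of diffeomorphisms supported in horizontal annuli. The two twists have opposite exponents.

Suppose we compose $X'$ with a diffeomorphism supported in a lift of a horizontal annulus, closer to $I_0$ than all the previous errors. This composes the induced torus map with the corresponding diffeomorphism. We can therefore cancel the factors one at a time. We use pairwise disjoint annuli in $\gamma\times(2,4)$, and we leave the two twists until last. The two opposite twists together form a commutator supported in the annulus that they span. Commutators with disjoint supports combine into a single commutator. So we obtain $a',b'$ supported in $\gamma\times(2,4)$, and a diffeomorphism $u$ with compact support in $U_1\cup U_2$, such that
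\[
[a',b']^{-1}X'=uXu^{-1}.
\]

All the generators occurring in $W$ are the identity on $\gamma\times(2,4)$. Replacing $a,b,y$ by $aa',bb',uy$ therefore makes the relation hold at this end of $P$. The classes in $\Mod(S,Z)$ are unchanged.

For the last assertion, we may multiply $x$ and $y$ by any powers of a twist supported in $\gamma\times I_0$. We may also multiply the other generators by any powers of a twist supported in an annulus of $\gamma\times(2,4)$ that misses the supports of $a'$ and $b'$. Neither operation changes $[x,y]$ or $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $\rho$ be the monodromy, and let $\sigma$ be the canonical reduction system of its image. For each complementary piece $P$, let $\rho_P$ be the induced homomorphism to $\Mod(S,Z)$. If $\rho_P$ has trivial or infinite cyclic image, then it lifts to $\DD$.

Suppose no $\rho_P$ has large image, as is always the case when $h\le1$. These lifts, together with twists supported in thin annuli about $\sigma$, generate a free abelian group of diffeomorphisms. It maps isomorphically onto a subgroup of $\Mod(\Sigma_g)$ containing the image of $\rho$. So $\rho$ lifts.

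Now let $h\ge2$. The Euler numbers on the two sides of a curve $\gamma$ of $\sigma$ are opposite, since \eqref{eq:rel} holds in $\Mod(\Sigma_g)$. The two sides also induce opposite orientations on $\gamma$. So we can choose one smooth action $\chi_\gamma$ with the correct Euler number for both sides. We claim that the conclusion of Lemma~\ref{lem:collar} holds for every piece.

This is clear if $\rho_P$ has trivial or cyclic image. If $\rho_P$ has large image and is in case (1) of Theorem~\ref{thm:simple}, then it follows from Proposition~\ref{prop:piece}.

In case (2), we identify $S$ with $\Sigma_h$ and add a marked point. As in \cite{BCS}, let $u\colon\Sigma_h\to\Sigma_h$ be a retraction onto a nonseparating circle followed by a nontrivial rotation of that circle. It has degree $0$ and no fixed points. Pushing two points along $p\mapsto(p,u(p))$ defines a lift $\rho'$ of $\rho_P$ to the mapping class group with two marked points.

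The image of $\rho'$ has level $m$. Indeed, replace both marked points by one-holed tori; point pushes then lift to products of bounding pair maps and separating twists. Any invariant curve would have to bound a disk containing both marked points, as we see by forgetting the second point. That would make $u$ homotopic to the identity. So the image is irreducible and nonabelian, and hence large.

There are two marked points, so $\rho'$ is in case (1) of Theorem~\ref{thm:simple}. Its Euler number at the new point is $(2-2h)\deg u=0$. Apply Proposition~\ref{prop:piece} and Lemma~\ref{lem:collar} to $\rho'$, with the trivial action on the new boundary circle. Then extend by the identity over the new disk. This proves the claim.

The actions on the pieces agree along $\sigma$ and are products near it. So they glue to a smooth action on $\Sigma_g$. The induced homomorphism to $\Mod(\Sigma_g)$ agrees with $\rho$ on each piece. It therefore differs from $\rho$ by a homomorphism into the group generated by the twists about $\sigma$, which commute with both. By the last assertion of Lemma~\ref{lem:collar}, we can correct this difference. The resulting action lifts $\rho$.
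\end{proof}

The exceptional case does not conflict with the theorem of \cite{BCS} that the point-pushing subgroup has no lift to $\Diff(\Sigma_h,*)$. In our construction the marked point is replaced by a circle, and the action on that circle need not come from a linear action on a tangent plane.

\end{document}
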